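\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm,enumerate}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\res}{\mathrm{res}}

\begin{document}
\title{Linearizability and local integrability\\ of polynomial vector fields:\\ The decision problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Poincar\'e's linearization problem is algorithmically unsolvable. In a suitable fixed dimension, no algorithm decides whether a quadratic vector field with rational coefficients is formally (equivalently, smoothly) linearizable at a hyperbolic stationary point. The same holds for the existence of a formal first integral $\xi\eta+\cdots$, even when the linear part is diagonalizable. Consequently no effective list of mechanisms, such as Darboux or Liouvillian first integrals and reversibility, can account for all linearizable or all integrable cases. We also show that the existence of an analytic invariant manifold with given tangent space is undecidable. The proofs rest on an explicit linearizable polynomial system in dimension eight whose linearizing map contains Jacobi's theta series.\\
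MSC (2020): 34C20, 34C14, 37C15, 03D35, 11U05.\\
Key words: Linearization, formal first integral, resonance, theta function, Hilbert's tenth problem.
\end{abstract}

\section{Introduction}

By a theorem of Singer \cite{Singer}, Liouvillian integrability of a planar rational vector field is witnessed by a finite set of algebraic data. Aziz, Christopher, Pantazi and Walcher \cite{ACPW} extended this to every dimension, with data in a finite extension of the rational function field, and Christopher, Pantazi and Walcher \cite{CPW} showed that the extension cannot be avoided.

A principal use of such data is local. At a resonant stationary point, linearizability and the existence of a first integral generally impose infinitely many conditions on a polynomial vector field. The established method is to compute some of these, and then to find a Darboux or Liouvillian first integral, a reversing symmetry, or another finite reason why all the others hold; see \cite{CMR,RS} for the plane and \cite{AC} for dimension three. The results of \cite{CPW} show that the supply of such reasons grows with the dimension. In the present paper we ask whether the supply can ever be complete, and we prove that it cannot, even for quadratic vector fields in a fixed dimension.

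The question whether local problems for polynomial vector fields are decidable goes back to Arnold \cite{Arnold}. The closest earlier results are those of Korda \cite{Korda} and of Shevchenko, Liu and Liu \cite{SLL}, who proved that stability is undecidable. Their vector fields are homogeneous, with zero linear part; at a hyperbolic point stability is read off from the eigenvalues. Hilbert's tenth problem was applied to power series solutions of implicit ordinary and of partial differential equations by Adler \cite{Adler} and by Denef and Lipshitz \cite{DL}. Da Costa and Doria \cite{dCD} treated the integrability of Hamiltonians given by non-polynomial expressions. To our knowledge the decidability of the linearization problem has remained open.

After some preliminaries on resonant terms, we construct a polynomial vector field which is linearizable, and for which one coordinate, written in linearizing coordinates, involves only the monomials $a^{n^2}b^{n^2-n}$, $n\in\Z$, in two of the variables. As in the examples of \cite{CPW}, we then add a quadrature, with a product of theta functions in place of an algebraic function. The resonance condition for this quadrature is an arbitrary Diophantine equation. In the final section we make the stationary point hyperbolic, the coefficients rational and the degree equal to two, and we give an explicit example.

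\section{Background and statement of the problem}

All vector fields are real and vanish at the origin of $\R^n$, except for the symmetries in Section \ref{thetasec}. We regard them as derivations of $\OO=\R[[x_1,\ldots,x_n]]$, and write $\mm$ for the maximal ideal. A vector field is {\em hyperbolic} if its linear part has no eigenvalue on the imaginary axis. Two known theorems will be used.

\begin{itemize}
\item (Davis, Putnam, Robinson, Matiyasevich; see \cite{Mat}.) For every recursively enumerable set $M\subseteq\N$ there is a polynomial $P$ with integer coefficients such that $t\in M$ if and only if $P(t,n_1,\ldots,n_k)=0$ has a solution in integers. There are such sets $M$ whose complement is not recursively enumerable.
\item (Sternberg, Chen; see \cite{Chen}.) Two hyperbolic germs of $C^\infty$ vector fields are $C^\infty$ conjugate if and only if they are formally conjugate.
\end{itemize}

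\begin{definition}
A vector field is {\em linearizable} if it is formally conjugate to its linear part, and {\em orbitally linearizable} if this is true after multiplication by a unit of $\OO$. A {\em pencil} is a family $\X_t=\mathcal Y+t\mathcal Z$, $t\in\N$, where $\mathcal Y$ and $\mathcal Z$ are polynomial vector fields with rational coefficients. It is {\em quadratic} if both have degree at most two.
\end{definition}

We are concerned with the following
\begin{center}
{\bf Decision problems}: Given a polynomial vector field over $\Q$,
\end{center}
\begin{enumerate}
\item decide whether it is linearizable;
\item decide whether a given first integral of its linear part is the leading term of a formal first integral.
\end{enumerate}
For a planar saddle with eigenvalues $\pm1$ and the first integral $\xi\eta$, the second problem is the center problem in Dulac's form. For its higher dimensional version see \cite{LPW}. In the statements below, $\xi$ and $\eta$ denote two of the coordinates, and dots stand for terms of higher order. The main result is as follows.

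\begin{theorem}\label{main}
For every recursively enumerable set $M\subseteq\N$ there is a quadratic pencil of hyperbolic vector fields $\X_t$ such that, for every $t\in\N$, the following are equivalent.
\begin{enumerate}[(a)]
\item $t\notin M$.
\item $\X_t$ is linearizable.
\item $\X_t$ is $C^\infty$ conjugate to its linear part near the origin.
\item $\X_t$ is orbitally linearizable.
\item $\X_t$ has a formal first integral $\xi\eta+\cdots$.
\item $\X_t$ has as many functionally independent formal first integrals as its linear part.
\end{enumerate}
\end{theorem}

The linear parts in Theorem \ref{main} have nontrivial Jordan blocks. For first integrals and for conjugacy these can be avoided.

\begin{theorem}\label{diag}
For every recursively enumerable set $M\subseteq\N$ there are quadratic pencils $\X_t$ and $\X_t^0$, with the same hyperbolic and diagonalizable linear parts, such that the following are equivalent: $t\notin M$; $\X_t$ has a formal first integral $\xi\eta+\cdots$; $\X_t$ and $\X_t^0$ are formally conjugate; $\X_t$ and $\X_t^0$ are $C^\infty$ conjugate near the origin.
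\end{theorem}

There is also a statement in the analytic category.

\begin{theorem}\label{analytic}
For every recursively enumerable set $M\subseteq\N$ there is a pencil $\X_t$ with the following property. One has $t\notin M$ if and only if $\X_t$ admits a germ of analytic invariant manifold at the origin whose tangent space is the sum of the generalized eigenspaces for the nonzero eigenvalues.
\end{theorem}

\begin{corollary}\label{cor}
Each of the following holds in a suitable fixed dimension.
\begin{enumerate}[(a)]
\item The quadratic hyperbolic vector fields over $\Q$ with any given one of the properties (b)--(f) of Theorem \ref{main} do not form a recursively enumerable set. In particular both decision problems are unsolvable.
\item No algorithm decides whether a cubic Hamiltonian over $\Q$ with a critical point at the origin can be reduced to its quadratic part by a formal symplectic transformation.
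\item There is a hyperbolic matrix $L$ over $\Q$ for which no computable function $N$ has the following property: every vector field of degree $d$ over $\Q$, with linear part $L$, which is linearizable up to order $N(d)$, is linearizable.
\end{enumerate}
\end{corollary}

\begin{remark}
Consider any collection of sufficient conditions for linearizability, or for the existence of a first integral $\xi\eta+\cdots$, whose witnesses are finite objects that one algorithm can verify. The vector fields covered by these conditions form a recursively enumerable set. By part (a), some linearizable, respectively integrable, quadratic vector fields are therefore always missed.
\end{remark}

\begin{remark}
The dimensions are large, and we do not claim that the linearizing series converge. The planar center problem, analytic linearizability, and linearizability with a diagonalizable linear part are not settled here. Neither is the decidability of Liouvillian integrability itself.
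\end{remark}

\section{Preliminaries}

From here on all eigenvalues will be real. A formal vector field has a Jordan decomposition $\X=\X_s+\X_n$ into commuting derivations, which induce the semisimple and the nilpotent part of $\X$ on every $\OO/\mm^k$; see \cite{Walcher}. For $G\in\OO$ we denote by $G^{\res}$ the component of $G$ in the kernel of $\X_s$, and call it the {\em resonant part}. On the other generalized eigenspaces of $\OO/\mm^k$ the map $\X$ is invertible. Passing to the limit one obtains
\begin{equation}\label{split}
G=G^{\res}+\X\Phi\quad\text{with some }\Phi\in\mm.
\end{equation}
A formal map $\iota$ with $\iota(0)=0$ is a {\em morphism} from $\mathcal Y$ to $\X$ if $\iota^*\circ\X=\mathcal Y\circ\iota^*$. Then $\iota^*$ respects generalized eigenspaces modulo every power of the maximal ideal. Hence it intertwines the semisimple parts and the nilpotent parts, and
\begin{equation}\label{natural}
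\iota^*(G^{\res})=(\iota^*G)^{\res}.
\end{equation}

\begin{definition}
Let $G\in\mm$. We call the pair $(\X,G)$ {\em free} if $G^{\res}=0$. We call it {\em obstructed} if there is a morphism $\iota$ from a diagonal linear vector field $S$ to $\X$ such that $(\iota^*G)^{\res}\neq0$.
\end{definition}

To a pair we attach two vector fields with two additional variables:
\begin{equation}\label{hat}
\widehat\X=\X+(1+G)\,\xi\,\partial_\xi-\eta\,\partial_\eta,\qquad
\widehat\X^0=\X+\xi\,\partial_\xi-\eta\,\partial_\eta .
\end{equation}
They have the same linear part.

\begin{lemma}\label{hatlem}
\begin{enumerate}[(a)]
\item If $(\X,G)$ is free, then $\widehat\X$ is formally conjugate to $\widehat\X^0$ and has a formal first integral $\xi\eta+\cdots$.
\item If $(\X,G)$ is obstructed, then $\widehat\X$ has no formal first integral $\xi\eta+\cdots$.
\item If $(\X,G)$ is obstructed and $\X$ is linearizable, then no formal first integral of $\widehat\X$ depends on $\xi$.
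\end{enumerate}
\end{lemma}
\begin{proof}
For (a), write $G=\X\Phi$ and replace the coordinate $\xi$ by $\xi e^{-\Phi}$.

A series $\sum\varphi_{ij}(x)\xi^i\eta^j$ is a first integral of $\widehat\X$ if and only if
\begin{equation}\label{coeff}
\X\varphi_{ij}=(j-i-iG)\,\varphi_{ij}\quad\text{for all }i,j.
\end{equation}
If $\varphi_{11}(0)=1$, then $G=-\X\log\varphi_{11}$. Thus $\iota^*G$ lies in the image of $S$ and has zero resonant part. This proves (b).

For (c) we may assume that $\X$ is linear. Let $I$ be the ideal generated by the components of $\X_n$. These are linear forms, so $\OO/I$ is a domain and each $I^k/I^{k+1}$ is a free module over it. Since $\X_n\OO\subseteq I$, the derivation $\X_n$ acts on this module linearly over $\OO/I$. The action is nilpotent, because it is nilpotent on the polynomials of degree $k$ which generate the module.

Let $i>0$ and take $\Phi$ from \eqref{split}. By \eqref{coeff}, the component $\psi$ of $e^{i\Phi}\varphi_{ij}$ for any eigenvalue $\lambda$ of $\X_s$ satisfies
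\[
\X_n\psi=\rho\,\psi,\qquad \rho=j-i-\lambda-iG^{\res}.
\]
As $S$ has zero nilpotent part, $\iota^*I=0$. On the other hand $\iota^*\rho$ is not constant, so $\rho\notin I$. If $\psi\in I^k\setminus I^{k+1}$ for some $k$, then a power of $\rho$ annihilates the class of $\psi$ in $I^k/I^{k+1}$, which is impossible. Hence $\psi=0$ for all $\lambda$, and $\varphi_{ij}=0$.
\end{proof}

We also need Diophantine equations in a special form. Let $p_0,p_1,\ldots$ be the primes, and recall that $1,\sqrt{p_0},\sqrt{p_1},\ldots$ are linearly independent over $\Q$.

\begin{lemma}\label{diolem}
Let $M\subseteq\N$ be recursively enumerable. There exist $k$, $r$ and numbers $\alpha_j,\beta_j,\gamma,\gamma'$ in $\Z\sqrt{p_1}+\cdots+\Z\sqrt{p_r}$ such that $t\in M$ if and only if
\begin{equation}\label{dio}
\sum_{j=1}^k\left(\alpha_jn_j^2+\beta_jn_j\right)+\gamma+\gamma't=0
\end{equation}
has a solution in $\Z^k$. One may assume that all $\alpha_j+\beta_j$, all $\beta_j$, and all $\gamma+\gamma't$ with $t\in\N$ are nonzero.
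\end{lemma}
\begin{proof}
Start from a polynomial $P$ which defines $M$, and introduce an unknown for each intermediate result in its evaluation. This gives a system of equations of the types $n_i=1$, $n_i=t$, $n_i=0$, $n_i+n_j=n_l$ and $n_in_j=n_l$, in which we let the first type occur. An equation of the last type is equivalent to the two equations
\[
n_m=n_i+n_j,\qquad n_m^2-n_i^2-n_j^2=2n_l
\]
with a new unknown $n_m$. For each unknown $n_j$ now present, add one more unknown $n_j'$ and the equation $n_j-n_j'=0$. Finally multiply the $i$-th equation by $\sqrt{p_i}$ and take the sum. The equations $n_j-n_j'=0$ and $n_i=1$ ensure the last assertion.
\end{proof}

\section{A linearizable system for the theta function}\label{thetasec}

That theta functions satisfy polynomial differential systems has been known since Jacobi and Halphen; see \cite{Brezhnev}. The first of the two systems below extends the periodic Toda lattice with two particles, and the symmetries we use are those of the heat equation, which go back to Lie \cite{Olver}. What we need in addition is a chart in which the system is polynomial and has a linearizable stationary point.

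\subsection{The differential equations}

On $\R^6$, with coordinates $A,B,p,v,h,\theta$, define vector fields $\delta$ and $D$ by
\begin{equation}\label{table}
\begin{aligned}
\delta A&=pA, & DA&=(p^2+2pv+4B+4h)A,\\
\delta B&=-pB, & DB&=(4A+4h-2pv)B,\\
\delta p&=2(B-A),\qquad & Dp&=4v(B-A)+2p(h-A),\\
\delta v&=A+h, & Dv&=pA+2v(A+h),\\
\delta h&=0, & Dh&=2h^2-2AB,\\
\delta\theta&=v\theta, & D\theta&=(A+h+v^2)\theta .
\end{aligned}
\end{equation}

\begin{lemma}\label{thetalem}
There are convergent power series $A,B,p,v,h,\theta$ in $a,b$ which satisfy \eqref{table} with $\delta=a\partial_a-b\partial_b$ and $D=a\partial_a$, such that
\begin{equation}\label{theta}
\theta(a,b)=\sum_{n\in\Z}a^{n^2}b^{n^2-n}.
\end{equation}
Moreover $A/a$, $B/b$, $p$, $\theta$ are power series with constant term $1$, while $v$ and $h$ vanish at the origin.
\end{lemma}
\begin{proof}
We compute for small positive $a,b$. With $q=ab$ and $\zeta=1/b$ one has $\delta=\zeta\partial_\zeta$ and $D=q\partial_q$. The functions
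\[
f_0=\sum_{n\in\Z}q^{n^2}\zeta^n=\theta(a,b),\qquad
f_1=\sum_{n\in\Z+\frac12}q^{n^2}\zeta^n=(a/b)^{1/4}\,\theta(b,a)
\]
satisfy the heat equation $Df=\delta^2f$. For $\epsilon\in\{0,1\}$ put
\[
\Theta_\epsilon=\sum_{j\equiv\epsilon\ (2)}q^{j^2/2}\zeta^j,\qquad
s_\epsilon=\sum_{l\equiv\epsilon\ (2)}q^{l^2/2}.
\]
The substitution $j=m+n$, $l=m-n$ in the double series gives
\begin{align*}
f_0^2&=s_0\Theta_0+s_1\Theta_1, & f_0\,\delta^2f_0-(\delta f_0)^2&=(Ds_0)\Theta_0+(Ds_1)\Theta_1,\\
f_1^2&=s_1\Theta_0+s_0\Theta_1, & f_1\,\delta^2f_1-(\delta f_1)^2&=(Ds_1)\Theta_0+(Ds_0)\Theta_1.
\end{align*}
Define functions $h$ and $c$ of $q$ by $h\pm c=D\log(s_0\pm s_1)$, so that
\[
Ds_0=hs_0+cs_1,\qquad Ds_1=hs_1+cs_0.
\]
Then $h$ and $q^{-1/2}c$ are convergent power series in $q$, with constant terms $0$ and $1$. Set
\[
A=c\,\frac{f_1^2}{f_0^2},\quad B=c\,\frac{f_0^2}{f_1^2},\quad v=\delta\log f_0,\quad w=\delta\log f_1,\quad p=2(w-v).
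\]
The assertions about constant terms are immediate. The identities above say that $\delta v=A+h$ and $\delta w=B+h$, and the left column of \eqref{table} follows.

The heat equation now reads
\[
D\log f_0=A+h+v^2,\qquad D\log f_1=B+h+w^2 .
\]
This is the formula for $D\theta$. Applying $\delta$ we get $Dv=pA+2v(A+h)$ and $Dw=-pB+2w(B+h)$, hence also the formula for $Dp$. Next let
\[
\mu=D\log c-\left(\tfrac12p^2+2A+2B+4h\right),
\]
and note that $\delta\mu=0$. From the definitions of $A$ and $B$,
\[
D\log A=\mu+p^2+2pv+4B+4h,\qquad D\log B=\mu+4A+4h-2pv .
\]
Comparing the first of these with
\[
D(A+h)=\delta(Dv)=(p^2+2pv+2B+4h)A+2h^2
\]
one finds $\mu A=2h^2-2AB-Dh$. The right-hand side is a function of $q$, since $AB=c^2$. Applying $\delta$ gives $\mu pA=0$. Thus $\mu=0$, and the remaining three formulas hold.
\end{proof}

\subsection{Symmetries}

We return to the vector fields \eqref{table} on $\R^6$. Let $\g$ be the real span of $\delta$, $D$ and
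\[
E=\theta\partial_\theta,\quad \partial_v,\quad \partial_h,\quad
H=4A\partial_A+4B\partial_B+2p\partial_p+2v\partial_v+4h\partial_h+\theta\partial_\theta .
\]

\begin{lemma}\label{lielem}
\begin{enumerate}[(a)]
\item For all $\alpha,\beta\in\R$, the bracket with $\alpha D+\beta\delta$ is a nilpotent endomorphism of $\g$.
\item The span $U$ of the polynomials $\delta^j\theta$, $j\geq0$, is stable under every element of $\g$.
\end{enumerate}
\end{lemma}
\begin{proof}
The vector field $D_0=D-2v\delta$ sends $A,B,p,v,h,\theta$ to
\[
(p^2+4B+4h)A,\quad 4(A+h)B,\quad 2p(h-A),\quad pA,\quad 2h^2-2AB,\quad (A+h-v^2)\theta .
\]
On each of the six coordinates one finds $[\delta,D_0]=-2(A+h)\delta$. For instance
\[
[\delta,D_0]A=-4pA^2-2p(h-A)A=-2(A+h)\,pA.
\]
Since $[\delta,2v\delta]=2(A+h)\delta$, we have $[\delta,D]=0$. The other brackets are read off from \eqref{table}:
\begin{align*}
[E,\delta]&=0, & [\partial_v,\delta]&=E, & [H,\delta]&=2\delta, & [\partial_h,\delta]&=\partial_v,\\
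[E,D]&=0, & [\partial_v,D]&=2\delta, & [H,D]&=4D, & [\partial_h,D]&=H.
\end{align*}
Thus the bracket with $\alpha D+\beta\delta$ sends $\partial_h$ into $\langle\partial_v,H\rangle$, sends this space into $\langle\delta,D,E\rangle$, and annihilates the latter. This proves (a).

We have $E\theta=H\theta=\theta$, $\partial_v\theta=\partial_h\theta=0$ and $D\theta=\delta^2\theta$, so $W\theta\in U$ for all $W\in\g$. Now (b) follows by induction on $j$ from
\[
W\delta^{j}\theta=\delta\,W\delta^{j-1}\theta+[W,\delta]\,\delta^{j-1}\theta.\qedhere
\]
\end{proof}

\subsection{The linearization}

We now adjoin $a$ and $b$ as further variables. For $\alpha,\beta\in\R$ consider
\[
\V_{\alpha,\beta}=(\alpha+\beta)\,a\partial_a-\beta\,b\partial_b+\alpha D+\beta\delta
\]
on $\R^2\times\R^6$. Here $D$, $\delta$ and all other elements of $\g$ act on the second factor only. We pass to the coordinates $(a,b,x_1,\ldots,x_6)$ given by
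\begin{equation}\label{chart}
A=a(1+x_1),\quad B=b(1+x_2),\quad p=1+x_3,\quad v=x_4,\quad h=x_5,\quad \theta=1+x_6 .
\end{equation}
For $W\in\g$ the quotients $WA/A$ and $WB/B$ are polynomials. Hence $\V_{\alpha,\beta}$ and the elements of $\g$ are polynomial vector fields in the new coordinates. By \eqref{table}, $\V_{\alpha,\beta}$ vanishes at their origin. Its coefficients are linear forms in $\alpha,\beta$ over $\Z$.

\begin{proposition}\label{block}
There is an analytic local diffeomorphism
\[
\Psi:(\R^2\times\g,0)\to(\R^8,0)
\]
which transforms a linear system
\[
\dot a=(\alpha+\beta)a,\qquad \dot b=-\beta b,\qquad \dot W=N_{\alpha,\beta}W,
\]
with $N_{\alpha,\beta}$ nilpotent, into $\V_{\alpha,\beta}$. It satisfies
\begin{equation}\label{support}
\theta\circ\Psi=\sum_{n\in\Z}c_n(W)\,a^{n^2}b^{n^2-n},
\end{equation}
where the $c_n$ are power series with $c_n(0)=1$.
\end{proposition}
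\begin{proof}
In the chart \eqref{chart}, Lemma \ref{thetalem} provides an analytic map $\sigma(a,b)=(a,b,x(a,b))$ with $\sigma(0)=0$. It is a morphism from $S=(\alpha+\beta)a\partial_a-\beta b\partial_b$ to $\V_{\alpha,\beta}$. Let $\exp(W)$ denote the time one map of a small element $W\in\g$, and define
\[
\Psi(a,b,W)=\exp(W)\bigl(\sigma(a,b)\bigr).
\]
With $\partial_i=\partial/\partial x_i$, the values of $D,\delta,H,\partial_v,\partial_h,E$ at the origin are
\[
\partial_1,\quad \partial_1-\partial_2,\quad 4\partial_1+4\partial_2+2\partial_3+\partial_6,\quad \partial_4,\quad\partial_5,\quad\partial_6 .
\]
These are linearly independent, so $\Psi$ is a local diffeomorphism.

Put $N_{\alpha,\beta}W=[W,\V_{\alpha,\beta}]=[W,\alpha D+\beta\delta]$, which is nilpotent by Lemma \ref{lielem}(a). The flow $\phi_\tau$ of $\V_{\alpha,\beta}$ satisfies $(\phi_\tau)_*W=e^{\tau N_{\alpha,\beta}}W$. Therefore
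\[
\phi_\tau\bigl(\Psi(a,b,W)\bigr)=\exp\bigl((\phi_\tau)_*W\bigr)\bigl(\phi_\tau(\sigma(a,b))\bigr)
=\Psi\bigl(e^{\tau S}(a,b),\,e^{\tau N_{\alpha,\beta}}W\bigr),
\]
and this is the asserted conjugacy.

The Taylor expansion of $\theta\circ\Psi$ with respect to $W$ is $\sum_k\frac1{k!}(W^k\theta)\circ\sigma$. By Lemma \ref{lielem}(b), each of its coefficients is a linear combination of the series
\[
(\delta^j\theta)\circ\sigma=\sum_{n\in\Z}n^j\,a^{n^2}b^{n^2-n}.
\]
This proves \eqref{support}.
\end{proof}

\section{Construction of the pencils}

Fix a recursively enumerable set $M$ and an equation \eqref{dio} for it. We say that a family of pairs $(\X_t,G)$ {\em represents} $M$ if the pair is obstructed for $t\in M$ and free for $t\notin M$.

\begin{proposition}\label{pencils}
The set $M$ is represented by pairs $(\X_t,G)$, where $\X_t$ is a quadratic pencil, $G$ is a linear form over $\Q$, and all eigenvalues of $\X_t$ are real and different from $0$ and $\pm1$. In addition one can arrange either one of the following:
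\begin{enumerate}
\item[(L)] every $\X_t$ is linearizable;
\item[(D)] every $\X_t$ has a diagonalizable linear part.
\end{enumerate}
\end{proposition}
\begin{proof}[Outline of proof]
We first represent $M$ by a product of the systems $\V_{\alpha,\beta}$. We then modify the pairs three times, in order to obtain
\begin{enumerate}[(i)]
\item nonzero eigenvalues, together with (L) or (D);
\item rational coefficients;
\item degree two.
\end{enumerate}
These steps occupy the next four subsections. At every stage $\X_t$ is affine in $t$, and $G$ does not depend on $t$.
\end{proof}

\subsection{Diophantine equations as resonance conditions}\label{ressec}

On $(\R^8)^k\times\R$, with last coordinate $y$, let
\begin{equation}\label{product}
\X_t=\sum_{j=1}^k\V_{\alpha_j,\beta_j}+(\gamma+\gamma't)\,y\partial_y,\qquad G=y\,\theta_1\cdots\theta_k ,
\end{equation}
where the $j$-th summand and the function $\theta_j$ belong to the $j$-th factor. By Proposition \ref{block}, $\X_t$ is analytically linearizable, and in the linearizing coordinates
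\begin{equation}\label{Gseries}
G=y\sum_{(n_1,\ldots,n_k)\in\Z^k}\ \prod_{j=1}^kc_{n_j}(W_j)\,a_j^{n_j^2}b_j^{n_j^2-n_j}.
\end{equation}
The semisimple part of $\X_t$ annihilates the $W_j$, and
\[
(\alpha+\beta)n^2-\beta(n^2-n)=\alpha n^2+\beta n.
\]
Hence each term of \eqref{Gseries} is an eigenfunction of the semisimple part, and its eigenvalue is the left-hand side of \eqref{dio}. In other words, $G^{\res}$ is the part of the sum \eqref{Gseries} which extends over the solutions of \eqref{dio}.

If $t\notin M$, the pair is therefore free. If $t\in M$, let $\iota$ be the inclusion of the invariant subspace $W_1=\cdots=W_k=0$, on which $\X_t$ is diagonal. Then $\iota^*G^{\res}$ is a nonempty sum of distinct monomials, so the pair is obstructed. Thus \eqref{product} represents $M$.

\subsection{Removing the zero eigenvalues}\label{scalesec}

Write $u_1,\ldots,u_m$ for linear coordinates in \eqref{product}, and $X_1,\ldots,X_m$ for the components of $\X_t$. We choose weights $w_i$ as follows.
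\begin{itemize}
\item For (L), let all $w_i=1$.
\item For (D), choose the $u_i$ over $\Q(\sqrt{p_1},\ldots,\sqrt{p_r})$ such that the linear part of $X_i$ involves only $u_i,\ldots,u_m$. This can be done independently of $t$, since $t$ occurs only in the separate equation for $y$. Let $w_i=m+i$.
\end{itemize}
With $\kappa=\sqrt{p_0}$ and $\pi(s,\widetilde u)=(s^{w_1}\widetilde u_1,\ldots,s^{w_m}\widetilde u_m)$, define $\widetilde\X_t$ by
\[
\dot s=-\kappa s,\qquad \dot{\widetilde u}_i=w_i\kappa\,\widetilde u_i+s^{-w_i}X_i\bigl(\pi(s,\widetilde u)\bigr).
\]
In both cases this system is polynomial, and $\pi$ is a morphism from $\widetilde\X_t$ to $\X_t$. If the $\lambda_i$ are the eigenvalues of $\X_t$, then those of $\widetilde\X_t$ are $-\kappa$ and the $\lambda_i+w_i\kappa$. They are nonzero elements of
\[
\Lambda=\Z\sqrt{p_0}+\Z\sqrt{p_1}+\cdots+\Z\sqrt{p_r}.
\]
In case (D) every term of $X_i$ other than $\lambda_iu_i$ acquires a positive power of $s$, so the new linear part is diagonal. In case (L), if $\varphi(u)$ are linearizing coordinates for $\X_t$, then $s$ and $s^{-1}\varphi(s\widetilde u)$ are linearizing coordinates for $\widetilde\X_t$.

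The pairs $(\widetilde\X_t,\pi^*G)$ still represent $M$. Free pairs remain free by \eqref{natural}. Now let $\iota(z)$ be a morphism from a diagonal system $\dot z=Sz$ which shows that $(\X_t,G)$ is obstructed, and let $w=\max w_i$. Then
\[
\widetilde\iota(s,z)=\bigl(s,\ s^{-w_1}\iota_1(s^wz),\ldots,s^{-w_m}\iota_m(s^wz)\bigr)
\]
is a morphism from the diagonal system $\dot s=-\kappa s$, $\dot z=(S+w\kappa)z$ to $\widetilde\X_t$. The resonant part of $\widetilde\iota^{\,*}\pi^*G$ is $(\iota^*G)^{\res}(s^wz)$, which is not zero. We drop the tildes again.

\subsection{Passing to rational coefficients}\label{ratsec}

The pairs $(\X_t,G)$ are defined over the real Galois extension $K=\Q(\sqrt{p_0},\ldots,\sqrt{p_r})$. An element $\tau$ of the Galois group changes the signs of some square roots, and this does not affect the solutions of \eqref{dio}. The conjugate pairs $(\X_t^\tau,G^\tau)$ arise from the same construction with the new signs. Hence they also represent $M$, they have nonzero eigenvalues in $\Lambda$, and they satisfy (L), respectively (D).

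Take separate variables $u^\tau$ for each $\tau$, and form
\[
\Bigl(\sum_\tau\X_t^\tau(u^\tau),\ \sum_\tau G^\tau(u^\tau)\Bigr).
\]
This pair is free when all its factors are. It is obstructed when one factor is, as one sees by setting the other variables equal to zero. Properties (L) and (D) pass to products.

Let $e_1,e_2,\ldots$ be a basis of $K$ over $\Q$. The linear substitution $u^\tau=\sum_l\tau(e_l)\,u^{(l)}$ is invertible. In the new variables the coefficients of the pair are fixed by the Galois group, and hence are rational.

\subsection{Reduction to degree two}

It is classical that one obtains a quadratic system by introducing monomials as new variables; see \cite{Kerner}. We add terms which prevent the new variables from creating obstructions to linearization. The following lemma completes the proof of Proposition \ref{pencils}.

\begin{lemma}\label{quadlem}
Let $\X_t$ be a pencil whose eigenvalues lie in $\Lambda$, and let $G$ be a polynomial over $\Q$ such that $(\X_t,G)$ represents $M$. Then $M$ is represented by pairs $(\X_t^\sharp,G^\sharp)$, where $\X_t^\sharp$ is a quadratic pencil and $G^\sharp$ is a linear form over $\Q$. Moreover $\X_t^\sharp$ is formally conjugate to the product of $\X_t$ and a diagonal linear vector field with eigenvalues in the open interval $(1,2)$.
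\end{lemma}
\begin{proof}
Let $d$ bound the degrees of $G$ and of the components $X_i(u)$ of $\X_t$. Introduce a variable $y_\mu$ for each multi-index $\mu$ with $1\leq|\mu|\leq d$. Put $y_0=1$, and identify $y_{e_i}$ with $u_i$, where $e_i$ is the $i$-th unit vector. For a polynomial $F$ of degree at most $d$ with $F(0)=0$, let $F^\sharp$ be the linear form obtained by replacing each $u^\mu$ with $y_\mu$.

For $|\mu|\geq2$ choose an index $i(\mu)$ with $\mu_{i(\mu)}>0$, and a rational number $\kappa_\mu\in(1,2)$, such that the $\kappa_\mu$ are distinct. Define $\X_t^\sharp$ by
\[
\dot u_i=X_i^\sharp,\qquad
\dot y_\mu=\sum_i\mu_i\,y_{\mu-e_i}X_i^\sharp+\kappa_\mu\bigl(y_\mu-u_{i(\mu)}\,y_{\mu-e_{i(\mu)}}\bigr).
\]
This is a quadratic pencil. Put $\varepsilon_\mu=y_\mu-u^\mu$, so that $\varepsilon_\mu=0$ for $|\mu|\leq1$. For $|\mu|\geq2$ one computes
\begin{equation}\label{triang}
\dot\varepsilon_\mu=\kappa_\mu\varepsilon_\mu+\sum_i\mu_i\,X_i^\sharp\,\varepsilon_{\mu-e_i}-\kappa_\mu u_{i(\mu)}\,\varepsilon_{\mu-e_{i(\mu)}}.
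\end{equation}
Thus the ideal $J$ generated by the $\varepsilon_\mu$ in $\OO=\R[[u,\varepsilon]]$ is invariant, and on $\OO/J=\R[[u]]$ the new pair induces $(\X_t,G)$. In particular obstructed pairs remain obstructed.

All eigenvalues of $\X_t^\sharp$ on the spaces $\OO/\mm^k$ lie in the direct sum $\Q\oplus\Lambda$. For $\rho\in\Q$ let $P_\rho$ be the projection onto the sum of the generalized eigenspaces with eigenvalues in $\rho+\Lambda$. In the limit it acts on $\OO$, commutes with $\X_t^\sharp$, and preserves invariant ideals.

The system \eqref{triang} is triangular with respect to $|\mu|$. Hence each $J^l/J^{l+1}$ has an invariant filtration whose quotients are of the form $\R[[u]]\,\varepsilon_{\mu^1}\cdots\varepsilon_{\mu^l}$. On such a quotient $\X_t^\sharp$ acts as $\X_t+\kappa_{\mu^1}+\cdots+\kappa_{\mu^l}$. The rational parts of the eigenvalues are therefore $0$ on $\OO/J$, greater than $1$ on $J$, and greater than $2$ on $J^2$.

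It follows that the subring $P_0\OO$ is mapped isomorphically onto $\OO/J$. The resonant part of $G^\sharp$ lies in this subring and is mapped to $G^{\res}$, so free pairs remain free. Likewise the series $\overline u_i=P_0u_i$, which are congruent to $u_i$ modulo $J$, satisfy $\X_t^\sharp\,\overline u_i=X_i(\overline u)$.

Finally let $J_\mu$ be the invariant ideal generated by $J^2$ and the $\varepsilon_\nu$ with $|\nu|<|\mu|$. On $J_\mu$ the rational parts of the eigenvalues are such numbers $\kappa_\nu$, or they exceed $2$. Thus $P_{\kappa_\mu}J_\mu=0$. By \eqref{triang}, the series $\overline\varepsilon_\mu=P_{\kappa_\mu}\varepsilon_\mu$ has linear part $\varepsilon_\mu$ and satisfies $\X_t^\sharp\,\overline\varepsilon_\mu=\kappa_\mu\overline\varepsilon_\mu$. The coordinates $(\overline u,\overline\varepsilon)$ give the asserted conjugacy.
\end{proof}

\subsection{Proofs of the theorems}

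\begin{proof}[Proof of Theorem \ref{main}]
Take the pairs of Proposition \ref{pencils} with property (L), and form $\widehat\X_t$ as in \eqref{hat}. Since $G$ is linear, this is a quadratic pencil, and its members are hyperbolic. We show that it has the required properties.

Lemma \ref{hatlem}(a) shows that (a) implies (b). Statements (b) and (c) are equivalent by the theorem of Sternberg and Chen, and clearly (b) implies (d) and (f). Since $\xi\eta$ is a first integral of the linear part, (d) implies (e).

Now let $t\in M$. Then (e) fails by Lemma \ref{hatlem}(b). By Lemma \ref{hatlem}(c), the formal first integrals of $\widehat\X_t$ are those of the linearizable vector field $\X_t-\eta\partial_\eta$. The linear part of $\widehat\X_t$ has the further independent first integral $\xi\eta$, so (f) fails as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{diag}]
Use Proposition \ref{pencils} with property (D), and take the pencils $\widehat\X_t$ and $\widehat\X_t^0$. Their eigenvalues $1$ and $-1$ are simple. Hence a formal conjugacy carries the first integral $\xi\eta$ of $\widehat\X_t^0$ to a first integral of $\widehat\X_t$ whose leading term is a nonzero multiple of $\xi\eta$. The assertion follows from parts (a) and (b) of Lemma \ref{hatlem} and the theorem of Sternberg and Chen.
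\end{proof}

\begin{proof}[Proof of Theorem \ref{analytic}]
Apply the construction of Subsection \ref{ratsec} directly to \eqref{product}, and add a variable $w$ with $\dot w=G$. By Proposition \ref{block} the resulting pencil is analytically conjugate to
\[
\dot z=Sz,\qquad \dot W=NW,\qquad \dot w=G(z,W).
\]
Here $z$ collects the variables $a_j,b_j,y$ of all conjugate factors, $N$ is nilpotent, and $S$ is diagonal. By the last assertion of Lemma \ref{diolem}, $S$ is invertible. An invariant manifold with the prescribed tangent space is a graph $W=W(z)$, $w=\Phi(z)$. Regarding $S$ as a derivation, we can write the invariance conditions as
\[
S(W)=NW,\qquad S(\Phi)=G(z,W(z)).
\]
As $S$ is semisimple and $N$ is nilpotent, the first condition forces $S(W)=0$. So the terms of \eqref{Gseries} keep their eigenvalues when $W(z)$ is substituted. If $t\in M$, the resonant part of $G(z,W(z))$ is then a nonempty sum of distinct monomials, each multiplied by a series with constant term $1$. Its part of lowest degree is not zero, and $\Phi$ does not exist.

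If $t\notin M$, take $W=0$, and define $\Phi$ by dividing each monomial of $G(z,0)$ by its eigenvalue. For the exponent belonging to $n\in\Z^k$, this eigenvalue is a nonzero algebraic integer of $K$ whose conjugates are all $O(1+|n|^2)$. Its norm is a nonzero integer, so its inverse grows at most polynomially with $|n|$. Hence $\Phi$ converges, and its graph in $W=0$ is the required manifold.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Choose $M$ such that its complement is not recursively enumerable. Then (a) follows from Theorem \ref{main}.

For (b), let $X_i(x)$ be the components of the pencil of Theorem \ref{main}, and consider the cubic Hamiltonian $\sum_i\pi_iX_i(x)$ with momenta $\pi_i$. If $t\notin M$, the cotangent lift of a linearization makes it quadratic. Conversely, if it can be made quadratic, then the Hamiltonian vector field is linearizable and has a formal first integral $\xi\eta+\cdots$. Restriction to the invariant subspace $\pi=0$ shows that $t\notin M$.

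For (c), replace the variable $y$ in \eqref{product} by two variables with $\dot y_1=\gamma y_1$, $\dot y_2=\gamma'y_2$, and replace $G$ by $G_t=y_1y_2^{\,t}\,\theta_1\cdots\theta_k$. The resonance condition is again \eqref{dio}. Subsections \ref{scalesec} and \ref{ratsec}, followed by \eqref{hat}, yield a computable sequence of polynomial vector fields over $\Q$ with a common hyperbolic linear part $L$. The $t$-th one is linearizable if and only if $t\notin M$. Linearizability up to a given order amounts to the solvability of finitely many polynomial equations over $\R$, which is decidable. A computable function $N$ would therefore decide membership in $M$.
\end{proof}

\subsection{An explicit system}

For a single equation no irrational numbers are needed, and the mechanism can be seen in small dimension.

\begin{example}
In the notation of \eqref{chart}, the quartic vector field $\V_{1,0}$ is given by $\dot a=a$, $\dot b=0$ and
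\begin{align*}
\dot x_1&=(1+x_1)(p^2+2pv+4B+4h-1), & \dot x_4&=pA+2v(A+h),\\
\dot x_2&=(1+x_2)(4A+4h-2pv), & \dot x_5&=2h^2-2AB,\\
\dot x_3&=4v(B-A)+2p(h-A), & \dot x_6&=(1+x_6)(A+h+v^2).
\end{align*}
Take a second copy in primed variables, multiply it by $-\ell$ for a positive integer $\ell$, and add the equations
\[
\dot y=y,\qquad \dot\xi=\bigl(1+y(1+x_6)(1+x_6')\bigr)\,\xi,\qquad \dot\eta=-\eta .
\]
This is a quartic system in dimension $19$ with integer coefficients. By the argument of Subsection \ref{ressec} and Lemma \ref{hatlem}, it is linearizable if and only if the Pell equation
\[
n_1^2-\ell\,n_2^2+1=0
\]
has no integer solution. Thus it is linearizable for $\ell=3$. For $\ell=61$ the least solution is $(n_1,n_2)=(29718,3805)$. In this case the system can be linearized up to and including order
\[
1+(2n_1^2-n_1)+(2n_2^2-n_2)=1\,795\,241\,576,
\]
but it is not linearizable, and it has no formal first integral $\xi\eta+\cdots$.
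\end{example}

\end{document}
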